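\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Imm}{\operatorname{Imm}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\so}{\mathfrak{so}}
\allowdisplaybreaks

\begin{document}

\title[Completeness of unweighted Sobolev metrics]{Completeness of unweighted Sobolev metrics on spaces of immersions in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article we prove that reparametrization-invariant Sobolev metrics with constant coefficients and of sufficiently high order are complete on the space of immersions of a closed manifold into Euclidean space. This confirms a conjecture of Mumford in every dimension and codimension, without curvature weights. We obtain metric completeness, geodesic completeness and the existence of minimizing geodesics. The main step is a curvature estimate along paths of immersions. Near an almost maximal point of curvature we construct a conformal foliation, and we show that its leaf space is preserved by the motion up to a negligible error.
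\end{abstract}

\maketitle

\section{Introduction}
Shape analysis compares immersed submanifolds by means of invariant Riemannian metrics on the space $\Imm(M,\RR^n)$, where $M$ is a closed, connected manifold of dimension $m<n$. We study the most basic family of such metrics,
\begin{equation}\label{metric}
G_f(h,h)=\sum_{i=0}^k a_i\int_M|\nabla^ih|_g^2\,\operatorname{vol}(g),\qquad a_i\ge0,\quad a_0,a_k>0 .
\end{equation}
Here $g=df^Tdf$ is the induced metric, $\nabla$ is its Levi-Civita connection and the $a_i$ are constants. These metrics are called unweighted, as they contain no curvature factors. We write $\Imm^l(M,\RR^n)$ for the immersions of Sobolev class $H^l$.

\subsection*{Contributions of the article}
We show that \eqref{metric} has all three completeness properties of the Hopf--Rinow theorem once its order is large.

\begin{thm}\label{thm:main}
For all $m<n$ there exists $k_0=k_0(m,n)>m/2+1$ such that the following holds for every $M$ and every metric \eqref{metric} of order $k\ge k_0$.
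\begin{enumerate}
\item The space $\Imm^k(M,\RR^n)$ is complete for the geodesic distance.
\item The spaces $\Imm^l(M,\RR^n)$, $l=k,k+1,\dots,\infty$, are geodesically complete.
\item Any two immersions in the same component of $\Imm^k(M,\RR^n)$ are joined by a minimizing geodesic.
\end{enumerate}
\end{thm}

The difficulty is that the Sobolev constants of $g$ might degenerate along a path of finite length. We exclude this in Theorem~\ref{thm:curvature}: a motion whose velocity has enough bounded covariant derivatives cannot create curvature of size $\rho^{-2}$ within time $\rho^{-m}$. Its proof has three parts.
\begin{enumerate}
\item Near a point where a suitable norm of the curvature is almost maximal, $M$ fibres conformally over a manifold $N$ which carries this curvature, and the velocity is constant in the horizontal directions (Sections~\ref{sec:splitting} and~\ref{sec:quotient}).
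\item At a critical point of the conformal factor, the motion does not change the isometry class of $N$ (Proposition~\ref{prop:step} and Appendix~\ref{app}).
\item If $N$ has the largest possible dimension, then it can be followed back to the initial time, where the curvature was not yet large (Section~\ref{sec:tracking}).
\end{enumerate}

\subsection*{Background and motivation}
We describe the earlier work on the problem and the origin of the tools.

\medskip\noindent\emph{Completeness in shape analysis.}
Sobolev metrics on immersions of general dimension were introduced by Bauer, Harms and Michor \cite{BHM}. Around 2013 Mumford conjectured that Sobolev metrics of sufficiently high order are geodesically complete; see \cite{BMW} for the history. The corresponding statement for diffeomorphism groups is known \cite{EM,BV}. For closed curves the conjecture was proved by Bruveris, Michor and Mumford \cite{BrMM}, and this was followed by results on metric completeness and minimizers \cite{Br15,NPV}, on manifold-valued curves \cite{BMM} and on fractional orders \cite{BHeM}.

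The closest earlier work is that of Bauer, Maor and Wirth \cite{BMW}. They prove completeness for surfaces, for metrics that contain mean curvature weights, by means of the Michael--Simon inequality. They ask whether unweighted metrics are complete, a question that they leave open already for $m=2$. Theorem~\ref{thm:main} answers it for high orders in all dimensions. We use their abstract completeness criterion in Section~\ref{sec:complete}.

\medskip\noindent\emph{Connections to holonomy and foliations.}
Parallel tensors force a manifold to split \cite{dR}, and functions with $\nabla^k\psi=0$ lead to products and cones \cite{Ga}. Theorem~\ref{thm:splitting} is an asymptotic version of these facts, and it uses the algebra of de Rham's decomposition. The resulting foliations are totally geodesic and homothetic, with horizontally parallel O'Neill tensor \cite{ON}. Exact foliations of related types are studied in \cite{NO,BGRV}. We also use results of Simons \cite{Si} and Alekseevskii \cite{Al} on algebraic curvature tensors. The terms moderate and negligible are borrowed from Colombeau \cite{Co}.

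\section{Notation}\label{sec:notation}
We write $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $R(X,Y,X',Y')=\langle R(X,Y)X',Y'\rangle$. We fix a large integer $s=s(m)$, whose size is dictated by Appendix~\ref{app}, and put
\[
\sigma=s+\tfrac12,\qquad \theta=10/s .
\]

\subsection{A norm of the curvature}
Let $0<\rho<1/3$ and $\lambda=1/|\log\rho|$. We use two kinds of linear functionals $\Lambda$ on functions $\psi\colon[0,\eps]\to\RR$, each with a length $\eps$ and an amplitude $A$:
\begin{align*}
\Lambda\psi&=\psi(0),&\eps&=\rho,& A&=\lambda\rho^{-2};\\
\Lambda\psi&=\sum_{i=0}^{s+3}(-1)^i\binom{s+3}{i}\psi\Big(\frac{i\eps}{s+3}\Big),&\eps&>0,& A&=2^{s+3}\lambda\rho^{-2}(\eps/\rho)^\sigma .
\end{align*}
For $v,w_1,w_2\in T_pM$ extend $w_1,w_2$ by parallel transport along $u\mapsto\exp_p(uv)$, and let $K(u)=R(w_1,w_2,w_2,w_1)$. The number $|\Lambda K|/A$ is the \emph{value} of the triple. A \emph{test} is a triple of vectors of length at most one. For the first functional we always take $v=0$.

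Let $\Phi_\rho(g)$ be the supremum of the values of all tests, over both kinds of functionals and all $\eps$. For a smooth metric on a closed manifold the values tend to zero as $\eps\to0$ or $\eps\to\infty$. Hence the supremum is attained, and it is continuous along smooth paths of metrics. If $\Phi_\rho(g)=1$, it is attained with $\eps\le\rho$. If $\Phi_\rho(g)\le1$, the value of any triple is at most $|w_1|^2|w_2|^2$ for the first functional, and at most $|v|^\sigma|w_1|^2|w_2|^2$ for the second.

\begin{lem}\label{lem:apriori}
If $\Phi_\rho(g)\le1$, then the curvature of $\rho^{-2}g$ has $C^{s,1/2}$-norm at most $C\lambda$.
\end{lem}
\begin{proof}
We rescale to $\rho=1$. By polarization and the characterization of H\"older spaces by finite differences, the components of $R$ in a parallel frame along any unit speed geodesic have $C^{s,1/2}$-norm $O(\lambda)$. This bounds the symmetrized derivatives of $R$ up to order $s$. By the Ricci identities and induction it bounds $\nabla^iR$ for $i\le s$.

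The metric and the connection form are therefore bounded in $C^s$ in normal coordinates and the radial frame \cite{Ei}. Let $R_p$ be the field whose components in the radial frame at $p$ are the Taylor polynomials of degree $s$ of those of $R$. It has $s+1$ covariant derivatives of size $O(\lambda)$, and $|R-R_p|\le C\lambda\operatorname{dist}(p,\cdot)^\sigma$. If $\operatorname{dist}(p,q)=\delta$, interpolation on a ball of radius $2\delta$ gives $|\nabla^s(R_p-R_q)|\le C\lambda\delta^{1/2}$. Since $\nabla^sR_p=\nabla^sR$ at $p$, the claim follows.
\end{proof}

Let $1/\lambda\le L\le1/\eps$. A function on $[0,\eps]$ is \emph{$L$-regular} if it and its first $s+3$ derivatives are bounded by $L$. A curve of speed at most two is $L$-regular if the components of its velocity in a parallel frame are. We write $R_*$ for any component of $R$ in that frame.

\begin{lem}\label{lem:curves}
Let $\Phi_\rho(g)\le1$ and $\eps\le\rho$.
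\begin{enumerate}
\item For an $L$-regular function $\psi$ and an $L$-regular curve,
\[
|\Lambda\psi|\le\eps^2L^CA,\qquad|\Lambda(\psi R_*)|\le\big(|\psi(0)|+\eps|\psi'(0)|+\eps^2\big)L^CA .
\]
\item Let two $L$-regular curves have the same initial frame and velocity, and let their initial accelerations differ by at most $\delta$. Then the two values of $\Lambda R_*$ differ by at most $(\eps\delta+\eps^2)L^CA$.
\end{enumerate}
\end{lem}
\begin{proof}
Only the second functional needs an argument, and the bound on $\Lambda\psi$ follows from $A\ge\lambda\eps^\sigma$. We take $\rho'=\min(\rho,1/L)$ as the unit of length. The interval becomes $[0,\eps']$ with $\eps'=\eps/\rho'\le1$, and the amplitude is at least $L^{-C}\eps'^\sigma$.

Let $\mathcal O$ be the normed algebra of functions of the form (polynomial of degree $s$)${}+O(u^\sigma)$. By Lemma~\ref{lem:apriori} the components of $R$ and $u\nabla R$ along a regular curve are bounded in $\mathcal O$. As $\Lambda$ annihilates polynomials of degree $s+2$, it has norm $O(\eps'^{\sigma+i})$ on $u^i\mathcal O$ for $i\le2$. In the new unit $\psi$ equals $\psi(0)+\rho'\psi'(0)u+L\rho'^2u^2\tilde\psi$ with $\tilde\psi$ bounded in $\mathcal O$. This gives (1).

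For (2) we interpolate linearly between the two velocity functions $v$. The variation field $y$ and the rotation $\Omega$ of the frame solve $y'=\dot v+\Omega v$, $\Omega'=R(v,y)$ with zero initial values. If $\dot v\in u^i\mathcal O$, then $y,\Omega\in u^{i+1}\mathcal O$ by Picard iteration, so the variation $\nabla_yR-\Omega\cdot R$ of $R_*$ lies in $u^i\mathcal O$. It remains to expand $\dot v$ as we expanded $\psi$.
\end{proof}

\subsection{Slow tensors}
Until the end of Section~\ref{sec:paths} we work with sequences of data $(M,g,\rho,\Lambda,p)$ such that
\[
\Phi_\rho(g)\le1,\qquad\eps\le\rho\to0 .
\]
The index is suppressed, and limits are taken along a fixed non-principal ultrafilter. We write $a\lesssim b$ if $|a|\le\eps^{-o(1)}b$. A quantity is \emph{small} if it is $O(\eps^c)$ for some $c>0$, and \emph{negligible} if it is $O(\eps^c)$ for all $c$. We use two elementary principles.
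\begin{itemize}
\item[(U)] A bound that holds along every sequence of elements of given sets holds uniformly on these sets. This follows by choosing almost worst elements.
\item[(D)] If each finite part of a countable list of conditions is met by some sequence, then a diagonal sequence meets all of them.
\end{itemize}

We pull $g$ back by $\exp_p$. Estimates for fields are required on the ball of radius $\varrho\eps$ for every fixed $\varrho$. After rescaling by $1/\eps$ these balls converge to flat ones, because $\lambda\to0$. A field is \emph{moderate} if it and its first $s/2$ derivatives are $O(\eps^{-C})$. By interpolation, a moderate negligible field has negligible derivatives of all orders below $s/2$. We will only differentiate errors a bounded number of times, independent of $s$.

A tensor field $T$ is \emph{slow} if there are $C^1$ fields $T_0,T_1,\dots$ with
\begin{equation}\label{slow}
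|T_i|\lesssim1,\qquad T-T_0\text{ and }\nabla T_i-T_{i+1}\text{ negligible for all }i .
\end{equation}
It is \emph{$\gamma$-slow} if this holds with $|T_i|\lesssim\eps^{-\gamma i}$. These classes are closed under tensor products, contractions and smooth equivariant functions of bounded fields.

We always assume that the $T_i$ are moderate. To achieve this, replace $T_i$ by the radial Taylor polynomial with coefficients $T_{i+l}(p)$, with a degree that tends to infinity slowly. This is a negligible change. The new field $\nabla T_i-T_{i+1}$ is moderate and has negligible integrals along geodesic segments, so it is negligible. In particular the Ricci identities apply to the $T_i$ up to negligible errors, and all $T_i$ are negligible if $T$ is. In applications of Lemma~\ref{lem:curves} we ignore negligible errors in functions and velocities, as they have a negligible effect on $\Lambda$.

Finally, a \emph{witness} is a test at $p$ whose value is at least $1-\eps^\alpha$ for some fixed $\alpha>1$.

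\section{The splitting of a witness}\label{sec:splitting}
In this section we show that a witness singles out a subbundle on which all slow tensors are invariant under an irreducible group of rotations.

\begin{thm}\label{thm:splitting}
Let $(v,w_1,w_2)$ be a witness. There exist a slow field $P$ of orthogonal projections, with image $W$ and kernel $U$, and a bundle of Lie algebras $\fg\subset\so(W)$ such that:
\begin{enumerate}
\item $w_1-Pw_1$ and $w_2-Pw_2$ are small;
\item $\fg$ acts irreducibly on $W$ and is spanned by the values of the $\fg$-valued algebraic curvature tensors;
\item every slow tensor is $\fg$-invariant up to a negligible error.
\end{enumerate}
\end{thm}
\begin{proof}
\emph{Step 1: a reduction of the structure group.}
Fix orthonormal frames at $p$. Let $\fh_\gamma\subset\so(m)$ be the annihilator of the limits of $T(p)$, where $T$ ranges over the $\gamma$-slow tensors with $T(p)$ bounded. These algebras grow as $\gamma$ decreases, so they equal a fixed $\fh$ for $0<\gamma\le\gamma_0$. We fix a sufficiently small $\gamma\le\gamma_0$.

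Choose a finite tuple $T$ of $(\gamma/2)$-slow tensors whose limit $T_\infty$ has annihilator $\fh$. Composing with the nearest point projection, we may assume that $T$ takes values in the orbit $\operatorname{O}(m)T_\infty$. A connected component of the set of frames in which $T=T_\infty$ is a principal bundle with a connected group $H$ and Lie algebra $\fh$. It carries the connection $\nabla^H=\nabla-\xi$, where $\xi$ has values in $\fh^\perp$ and $\nabla T=\xi\cdot T$. The field $\eps^{\gamma/2}\xi$ is $(\gamma/2)$-slow, and so is the field defined by any $H$-invariant tensor. Moreover:
\begin{equation}\label{smallatp}
\text{the non-invariant part of a $\gamma$-slow tensor is small at $p$.}
\end{equation}
Otherwise we could divide this part by its norm at $p$ and contradict $\fh_\gamma=\fh$.

\emph{Step 2: the factors.}
Let $\mathcal K$ be the space of algebraic curvature tensors with values in $\fh$. The curvature of $\nabla^H$ has values in $\fh$, and the part of $R$ orthogonal to $\mathcal K$ is a linear function of its part in $\Lambda^2\otimes\fh^\perp$. Hence $R=R'+R''$, where $R'\in\mathcal K$ and $\eps^\gamma R''$ is $(\gamma/2)$-slow.

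The values of the elements of $\mathcal K$ span an ideal of $\fh$. Decompose $\RR^m$ into its fixed space $V_0$ and irreducible subspaces $V_1,\dots,V_l$. As in de Rham's theorem, pair symmetry and the Bianchi identity show that each element of $\mathcal K$ is a sum of curvature tensors on $V_1,\dots,V_l$, which again lie in $\mathcal K$. So the ideal is a sum of ideals $\fg_i\subset\so(V_i)$, and $H$ preserves each $V_i$. Let $P_i$ be the corresponding fields of projections.

By Lemma~\ref{lem:curves}(1) with $L=\eps^{-C\gamma}$, the value of the witness is at most the sum of the values of the tests $(v,P_iw_1,P_iw_2)$, $i\ge1$, plus a small error. Thus $\sum_{i\ge1}|P_iw_1|^2|P_iw_2|^2$ is at least one minus a small quantity. This gives (1) for one index $i$, and we put $P=P_i$ and $\fg=\fg_i$. Then (2) holds.

\emph{Step 3: there is no cone in the directions of $W$.}
We claim:
\begin{equation}\label{nocone}
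\text{if $T$ is $\gamma$-slow and small at $p$, then $\eps^\gamma\nabla_XT$ is small for unit $X\in W_p$.}
\end{equation}
Put $Q(X,X')=\eps^{2\gamma}\langle\nabla_XT,\nabla_{X'}T\rangle$. By \eqref{smallatp} and irreducibility, $Q(X,\cdot)=q\langle X,\cdot\rangle$ for $X\in W_p$ up to a small error, with $0\le q\lesssim1$. We must show that $q$ is small.

The vector field $\frac12\eps^{2\gamma}\grad|T|^2$ is small, and its covariant derivative is $Q$ plus a small term. Pull back $g$ by its flow for the time $-\eps$. By the Lie series, the result is $g_1=g+\eps\beta$, where $\beta$ is $\gamma$-slow and $\beta+2Q$ is small. The connections and the $(1,3)$-curvature tensors of $g_1$ and $g$ differ by $\eps$ times expressions in $\beta,\nabla\beta,\nabla^2\beta$.

Evaluate the curvature of $g_1$ on the $g$-parallel fields $w_1,w_2$ along the $g$-geodesic of the witness, and call the result $K_1$. Lemma~\ref{lem:curves}(1) gives
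\[
|\Lambda K_1|/A\ge(1-2\eps q)(1-\eps^\alpha)-\eps\cdot(\text{small}).
\]
On the other hand, $g_1$ is isometric to $g$. For $g_1$, the acceleration of the curve and the derivatives of $w_1,w_2$ are $O(\eps^{1-C\gamma})$. By Lemma~\ref{lem:curves}, $|\Lambda K_1|/A$ is within $\eps^{2-C\gamma}$ of the $g_1$-value of $(v,w_1,w_2)$. Since $Q\ge0$ and $Q(w_i,w_i)-q$ is small, this value is at most $1-4\eps q+\eps\cdot(\text{small})$. As $\alpha>1$, the two inequalities prove \eqref{nocone}.

\emph{Step 4: invariance.}
Let $T$ be $\gamma$-slow and pointwise orthogonal to the $\fg$-invariant tensors. Split $\eps^\gamma\nabla^H$ into its parts $\mathcal D_W$ and $\mathcal D_U$. Since $\fg$ acts trivially on $U$, the fields $\mathcal D_U^lT$ are again orthogonal to the invariant tensors. They are small at $p$ by \eqref{smallatp}, and then so are all $\mathcal D_W^i\mathcal D_U^lT$ by \eqref{nocone}. The commutator of $\mathcal D_W$ and $\mathcal D_U$ has lower order and $\gamma$-slow coefficients, because $R'(W,U)=0$. By induction on the order, $\eps^{\gamma i}T_i(p)$ is small for every $i$.

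Now suppose that $T$ is even $(\gamma/2)$-slow, and let $e_i=\lim\log|T_i(p)|/\log\eps$. Then $e_i+\gamma i\ge\gamma i/2$. If some $e_i$ is finite, the minimum $e$ of the numbers $e_i+\gamma i$ is attained. By Taylor's formula $\eps^{-e}T$ is $\gamma$-slow, and this contradicts the previous paragraph. So all $e_i$ are infinite and $T$ is negligible. This proves (3) for all $(\gamma/2)$-slow tensors.

Finally, repeat the construction with a smaller $\gamma$. The new projection is $\fg$-invariant up to a negligible error and has the same limit as $P$, so it agrees with $P$ up to a negligible error. Hence $P$ is slow.
\end{proof}

We call $P$ the \emph{splitting of the witness}. For the rest of this section and in Section~\ref{sec:quotient}, all identities hold up to negligible errors. By irreducibility,
\begin{equation}\label{minimal}
\Pi P=0\quad\text{or}\quad\Pi P=P\qquad\text{for every slow orthogonal projection }\Pi .
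\end{equation}
In particular $P$ is unique. Vectors in $W$ are called horizontal and denoted by $X,X',X''$. Vectors in $U$ are called vertical and denoted by $x,y$. We write $g=g_W+g_U$, and $D$ for the sum of the connections induced on $W$ and $U$.

\begin{prop}\label{prop:structure}
There are a slow vertical field $\nu$ and a slow $U$-valued two-form $Z$ on $W$ with the following properties. Put $\langle J_yX,X'\rangle=\langle Z(X,X'),y\rangle$ and $B_y=J_y+\langle\nu,y\rangle\operatorname{Id}$. Then
\begin{gather}
\begin{gathered}
\nabla_x=D_x,\qquad\nabla_Xy=D_Xy-B_yX,\\
\nabla_XX'=D_XX'+Z(X,X')+\langle X,X'\rangle\nu,
\end{gathered}\label{S1}\\
D_X\nu=0,\qquad D_XZ=0,\qquad J_\nu=0,\qquad d\nu^\flat=0,\label{S2}\\
(D_xB)_y=B_yB_x+PR(\cdot,x)y,\label{riccati}\\
(D_xJ)_y+(D_yJ)_x=2\langle\nu,x\rangle J_y+2\langle\nu,y\rangle J_x .\label{killing}
\end{gather}
Products of endomorphisms $J_y$ and $(D_xJ)_y$ have scalar symmetric part. Every slow function $\psi$ satisfies
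\begin{equation}\label{functions}
d\psi(X)=0,\qquad d\psi\circ Z=0,\qquad\nabla^2\psi(X,\cdot)=-d\psi(\nu)\langle X,\cdot\rangle .
\end{equation}
\end{prop}
\begin{proof}
An invariant tensor vanishes if exactly one argument is horizontal, and an invariant symmetric endomorphism of $W$ is scalar. Applied to $\nabla P$ and its derivatives, this gives \eqref{S1}, the identity $D_X\nu=0$ and the statement on products. It also gives $d\psi(X)=0$, and the rest of \eqref{functions} follows by differentiation.

By \eqref{S1} and the Bianchi identity, the invariant three-tensor $\langle(D_XZ)(X',X''),y\rangle$ has cyclic sum zero. If $Z$ is not negligible, then $\fg$ preserves a complex structure. If $\fg$ has a centre, then $-\operatorname{Id}\in\exp\fg$ and there are no invariant three-tensors. Otherwise $\fg\subset\mathfrak{su}(W)$, so all its curvature tensors are Ricci-flat. By Simons' theorem \cite{Si}, an irreducible holonomy system is symmetric or transitive on the sphere, and nonzero symmetric ones are not Ricci-flat. The list of transitive groups \cite[7.13]{Be} leaves $\mathfrak{su}(W)$ and $\mathfrak{sp}(W)$. Among these only $\mathfrak{su}(3)$ has invariant three-tensors, and they are alternating. In all cases $D_XZ=0$.

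Equation \eqref{riccati} is the horizontal part of $R(X,x)y$. Pair symmetry of $R$ turns it into \eqref{killing} and $d\nu^\flat(x,y)=0$. Also $d\nu^\flat(X,y)=0$ and $d\nu^\flat(X,X')=-2\langle J_\nu X,X'\rangle$. The closed form $d\nu^\flat$ is therefore invariant under vertical flows, while $g_W$ has Lie derivative $-2\langle\nu,x\rangle g_W$. Hence $x(|J_\nu|^2)=4\langle\nu,x\rangle|J_\nu|^2$. For $x=Z(X,X')$ the left side vanishes by \eqref{functions}. Thus $|J_\nu|^2J_\nu=0$, which completes \eqref{S2}.
\end{proof}

\section{The quotient of a splitting}\label{sec:quotient}
In this section $P$ is a slow projection that satisfies \eqref{S1} and \eqref{S2}. We construct its leaf space and compare the curvatures of the two manifolds.

\begin{lem}\label{lem:quotient}
There are a pointed Riemannian manifold $(N,g_N)$, a map $\pi$ to $N$, both moderate, and a slow function $r$ with
\[
\ker d\pi=U,\qquad g_W=r^2\pi^*g_N,\qquad d\log r=-\nu^\flat,\qquad r(p)=1 .
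\]
Identify $W$ with $\pi^*TN$. Then the following holds.
\begin{enumerate}
\item The connection of $N$ is $D_X$ in horizontal directions and $\Lie_x=D_x+B_x$ in vertical directions.
\item The tensor $R-r^2\pi^*R^N-R|_U$ is slow.
\item Slow tensors on $N$ lift to slow tensors. A slow tensor on $W$ with $\Lie_xT=0$ descends to a slow tensor on $N$.
\item For a family of horizontal curves starting at $p$, the vertical part of the variation field lies in the image of $Z$.
\item Regard $Z$ as a linear map on $\so(W)$ by means of $g_N$. If $\alpha$ is pulled back from $N$ and $X,X'$ are horizontal lifts, then
\begin{equation}\label{bracket}
[X,Z(\alpha)]=Z(\nabla^N_X\alpha),\qquad2[Z(X,X'),Z(\alpha)]=Z([R^N(X,X'),\alpha]).
\end{equation}
\end{enumerate}
The errors in the displayed identities and in (1), (4) are bounded by $\eps^{-C}$ times the errors in \eqref{S1}, \eqref{S2} and a fixed number of their derivatives.
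\end{lem}
\begin{proof}
We define $r$ by integrating the closed form $\nu^\flat$. For $(X,x)\in W_p\oplus U_p$ follow the $D$-geodesic with velocity $X$, and then the $D$-geodesic whose velocity is the $D$-parallel translate of $x$. At scale $\eps$ this map is $C^1$-close to $\exp_p$, so it defines coordinates. Let $\pi(X,x)=X$, and let $g_N$ be the restriction of $r^{-2}g_W$ to the slice $\{x=0\}$. By \eqref{S1}, a variation field $Y$ of vertical geodesics satisfies the linear equation $(D_x+B_x)PY=0$. Integrating it gives the displayed identities.

Thus $\pi$ is a Riemannian submersion for $r^{-2}g_W+g_U$, and $r$ is constant in horizontal directions. This gives (1). The Ricci identity for $P$ and the Bianchi identity show that the components of $R$ with both horizontal and vertical arguments are slow. Since $r^{-2}g_W+g_U$ is slow, (2) follows from O'Neill's formula \cite{ON}. The first half of (3) follows from (1). For the second half note that $\Lie$ commutes with horizontal differentiation, so that all horizontal derivatives of $T$ are annihilated by $\Lie$, and restrict them to the slice.

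In (4), the vertical part of the variation field $Y$ along a curve $c$ has $D$-derivative $2Z(PY,c')$, and $Z$ is parallel along $c$. The first identity in \eqref{bracket} restates $D_XZ=0$. The second follows from it by the Jacobi identity, because the vertical part of $[X,X']$ is $2Z(X,X')$.
\end{proof}

We call $N$ the \emph{quotient}. Let $\Phi(N)$ be the largest value of a test at its base point, for the given functional $\Lambda$. The next lemma shows that passing to $N$ only causes errors of second order.

\begin{lem}\label{lem:compare}
The values of a horizontal test at $p$ in $M$ and in $N$ differ by $\lesssim\eps^2$. If $P$ is the splitting of a witness of value at least $1-\eps^\alpha$, where $1<\alpha<2$, then $\Phi(N)\ge1-2\eps^\alpha$.
\end{lem}
\begin{proof}
Let $c$ be an $\eps^{-o(1)}$-regular curve from $p$, with parallel fields $w_1,w_2$. Let $\vartheta'$ bound the vertical parts of $w_1(0),w_2(0)$, and let $\vartheta\ge\vartheta'$ also bound that of $c'(0)$. By \eqref{S1}, the derivative of $r\circ c$ and the covariant derivatives in $N$ of $d\pi(w_i)$ and $d\pi(c')$ are $\lesssim\vartheta$ at $u=0$. Lemmas~\ref{lem:quotient}(2) and~\ref{lem:curves}(1) give
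\begin{equation}\label{compare}
|\Lambda K-\Lambda K^N|\lesssim(\vartheta'^4+\eps\vartheta+\eps^2)A .
\end{equation}
Here $K^N$ is formed along $\pi\circ c$ from the parallel fields with initial values $Pw_i(0)$.

Let $c$ be the geodesic with velocity $v$. We apply \eqref{compare} to $c$, to the horizontal lift of $\pi\circ c$, and to the horizontal lift of the geodesic of $N$ with velocity $Pv$. The initial accelerations of the two lifts differ by $\lesssim\vartheta$. By Lemma~\ref{lem:curves}(2), estimate \eqref{compare} therefore also holds when $K^N$ belongs to the test $(Pv,Pw_1,Pw_2)$. The case $\vartheta=0$ is the first claim.

For a witness, take $\vartheta,\vartheta'$ minimal. Then $\vartheta'$ is small, and by the first claim the projected test has value at most $1-\vartheta^2+\eps^{2-o(1)}$. Now \eqref{compare} gives $\vartheta^2\lesssim\eps^\alpha$. So its right side is $o(\eps^\alpha A)$, which proves the second claim.
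\end{proof}

Two quotients are \emph{$\delta$-close} if for every fixed $\varrho$ their balls of radius $\varrho\eps$ have pointed Gromov--Hausdorff distance $O(\delta)$.

\begin{lem}\label{lem:GH}
If two quotients are negligibly close, then their metrics in suitable normal coordinates differ negligibly in $C^2$. In particular tests and slow tensors can be transferred from one to the other.
\end{lem}
\begin{proof}
Let $\delta$ be the distortion of an approximation. Points of a radial geodesic are mapped to points of excess $O(\delta)$, and hence negligibly close to a radial geodesic. Triangles of size $\delta^{1/10}$ at the base point show that angles are preserved up to a negligible error. So the approximation is negligibly close to an orthogonal map in normal coordinates. The two squared distance functions are moderate and differ negligibly, and thus so do their first four derivatives.
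\end{proof}

\section{Curvature bounds along paths of immersions}\label{sec:paths}
In this section we prove the main estimate. Let $f_t$ be a smooth path of smooth immersions, with velocity $h_t$ and induced metrics $g_t$.

\begin{thm}\label{thm:curvature}
There are $j=j(m,n)$ and $\rho_0=\rho_0(m,n)>0$ with the following property. Let $\rho\le\rho_0$ and $\tau\le\rho^{-m}$. If $\Phi_\rho(g_0)\le1/2$ and $|\nabla^ih_t|_{g_t}\le1$ for $0\le i\le j$ and $0\le t\le\tau$, then $\Phi_\rho(g_t)<1$ for $0\le t\le\tau$.
\end{thm}

Suppose that this fails. We obtain a sequence of paths with $j\to\infty$ and $\rho\to0$. We stop each path at the first time at which $\Phi_\rho=1$, and we fix the functional $\Lambda$, with its length $\eps\le\rho$, for which this value is attained. All tests below refer to this $\Lambda$. The previous sections apply at any sequence of times and points, and the components of $h_t$ are slow.

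\subsection{Short time intervals}
We have no useful bound for the second fundamental form, and we avoid it by a local change of coordinates. For fixed $p$, the vector field $\sum_i(f_t^i-f^i_t(p))\grad h_t^i$ vanishes at $p$. The Lie derivative of $g_t$ along it is $\partial_tg_t+2(f_t-f_t(p))\cdot\nabla^2h_t$. After pulling back by the flow of its negative we therefore have
\begin{equation}\label{gauge}
\partial_tg_t=-2\,(f_t-f_t(p))\cdot\nabla^2h_t .
\end{equation}
The right side and its covariant derivative are bounded near $p$. In these \emph{moving coordinates}, the metric and the connection change by $O(\Delta)$ during a time $\Delta$.

\begin{lem}\label{lem:stable}
Let $g,g'$ be two of our metrics near $p$, with $|g'-g|+|\nabla'-\nabla|=O(\delta)$ for a negligible $\delta$.
\begin{enumerate}
\item We have $R'-R=O(\delta^{1-\theta/2})$. The values of tests differ negligibly, and $g,g'$ have the same slow tensors.
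\item Let $P,P'$ be splittings of witnesses for $g,g'$, and let $PP'$ not tend to zero. Then $P'-P$ is negligible. If \eqref{S1}--\eqref{riccati} and the derivative of \eqref{S1} hold for both up to $O(\delta)$, then $P'-P$ and $\nabla'P'-\nabla P$ are $O(\delta^{1-\theta})$ in $C^1$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the holonomy around the geodesic triangle with vertices $q$, $\exp_qv$, $\exp_qw$ as a function of $(v,w)$. The functions for $g$ and $g'$ differ by $O(\delta)$, and by Lemma~\ref{lem:apriori} both are $O(\eps^{-C})$ in $C^{s-2}$. Their mixed second derivatives at zero give the curvature. So (1) follows by interpolation.

The first claim of (2) follows from (1) and \eqref{minimal}. Equations \eqref{S1}--\eqref{riccati} express $\nabla^2P$ as a polynomial in $P$, $\nabla P$ and the components $R(X,x,y,X')$. Put $z=(P'-P,\nabla'P'-\nabla P)$. The difference $P'-P$ interchanges $W$ and $U$ up to a quadratic error. So linearization in $P$ only produces components of $R$ with one or three horizontal arguments, and these are slow. Subtracting the two equations we obtain
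\[
\nabla z=\mathcal Az+O\big(\eps^{-C}(|z|^2+\delta^{1-\theta/2})\big)
\]
with a slow coefficient $\mathcal A$. If $|z(p)|\ge\delta^{1-3\theta/4}$, then $z/|z(p)|$ is slow. Its first component interchanges $W$ and $U$, so it is negligible by Theorem~\ref{thm:splitting}. Then so is its derivative, which is the second component. This is absurd. Hence $|z(p)|<\delta^{1-3\theta/4}$, and the equation gives the claim.
\end{proof}

The next result says that the quotient moves by much less than the metric.

\begin{prop}\label{prop:step}
There is $\gamma_*=\gamma_*(m)>0$ with the following property. Let $\Delta$ be negligible. For $t'\in[t-\Delta,t]$ let $P_{t'}$ be the splitting of a witness at $(t',p)$, negligibly close to $P=P_t$ in moving coordinates. Assume that the conclusions of Proposition~\ref{prop:structure} hold up to $O(\Delta^i)$ for all $i$, for $\psi=h_{t'}$ and for products of at most three factors. If $|\nu(p)|\le\Delta$ at time $t$, then the quotients $N$ and $N'$ at the times $t$ and $t-\Delta$ are $\Delta^{1+\gamma_*}$-close.
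\end{prop}
\begin{proof}
Primes refer to the time $t-\Delta$. We disregard errors $O(\Delta^{7/4})$; this includes all terms that are quadratic in the quantities of Lemma~\ref{lem:stable}. The bundle $U'$ is the graph of a map $\zeta\colon U\to W$, which is $O(\Delta^{1-\theta})$ in $C^1$. By \eqref{gauge}, \eqref{functions} and Lemma~\ref{lem:stable}, we have in $C^1$
\begin{equation}\label{beta}
\beta:=g'-g=2\varphi\,g_W+\beta_U,\qquad\varphi=-\int_{t-\Delta}^t(f_{t'}-f_{t'}(p))\cdot dh_{t'}(\nu_{t'})\,dt',
\end{equation}
where $\beta_U$ is a form on $U$.

Let $\mathcal F$ be the set of endpoints of horizontal curves from $p$ of length $O(\eps)$. The functions $r$, $|\nu|^2$ and $dh(\nu)$ are constant along $W$ and along the image of $Z$, at each time. So on $\mathcal F$ we have $r=1$ and $|\nu|\le2\Delta$. Wherever $|\nu|=O(\Delta)$, the quantities $\varphi$, $d\varphi(X)$ and $d\varphi\circ Z$ can be disregarded. Since $\nu'=O(\Delta^{1-\theta})$ on $\mathcal F$ and $\nu'\perp W'$, we also have $r'=1$ on $\mathcal F$.

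Let $\Sigma\colon N\to\mathcal F$ be the slice from the proof of Lemma~\ref{lem:quotient}. Let $c$ be a unit speed geodesic of $N$ from $y_0$ to $y_1$, with end velocities $e_0,e_1$. Lift it horizontally from $\Sigma(y_0)$ to an endpoint $q$. The projection of the lift to $N'$ has the same length as $c$, and its geodesic curvature is $\lesssim\Delta^{1-\theta}$. So its endpoints have distance $\operatorname{dist}_N(y_0,y_1)$.

Contracting the triangle spanned by $c$ and the base point, Lemma~\ref{lem:quotient}(4) gives a curve $b$ in $\mathcal F$ from $q$ to $\Sigma(y_1)$ with velocity $Z(\alpha)$, $|\alpha|\le1$. Along it $P'\dot b=-\zeta\dot b$. By the first variation formula,
\begin{equation}\label{firstvar}
\operatorname{dist}_{N'}(\pi'\Sigma y_0,\pi'\Sigma y_1)=\operatorname{dist}_N(y_0,y_1)-\Big\langle\int d\pi(\zeta\dot b),e_1\Big\rangle .
\end{equation}
Let $V$ be the field of Lemma~\ref{lem:linear} in the appendix. Up to $O(\Delta^{1+\gamma_*})$, the inner product in \eqref{firstvar} equals
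\[
\langle V(\Sigma y_1)-V(q),e_1\rangle=\langle V(\Sigma y_1),e_1\rangle-\langle V(\Sigma y_0),e_0\rangle .
\]
This is the first variation of the distance under the displacement $V\circ\Sigma$. Hence $y\mapsto\pi'\Sigma(\exp_yV(\Sigma y))$ has distortion $O(\Delta^{1+\gamma_*})$. The approximation can be made pointed at the cost of replacing $p$, at the time $t-\Delta$, by a point at distance $O(\Delta^{9/10})$ on a $W'$-horizontal geodesic through $p$. This replacement does not change $r'$, and \emph{we take this point as the base point of $N'$ in the statement}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:curvature}}\label{sec:tracking}
Witnesses exist at the final times. Among all sequences of witnesses, at arbitrary times and points, choose one whose splitting $P_0$ has the largest possible rank $d$. Let its value be at least $1-\eps^\alpha$, where $1<\alpha<2$, and let $N_0$ be its quotient. By Lemma~\ref{lem:compare}, $\Phi(N_0)\ge1-2\eps^\alpha$.

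A \emph{state} consists of a time, a point and a test $(v,w_1,w_2)$ there of value at least $1-3\eps^\alpha$. Every sequence of states is a witness. Such a sequence is \emph{admissible} if its splitting has rank $d$ and its quotient is negligibly close to $(N_0,\mu^2g_{N_0})$ for some $\mu\in[1-2\eps,1]$.

\emph{Step 1: a uniform lower bound for the rank.}
Say that a field is slow \emph{to order $l$} if \eqref{slow} holds for $i\le l$ on the ball of radius $l\eps$, with bounds $\eps^{-1/l}$ and errors $\eps^l$. Let $\mathcal C_l$ be the set of states at which no orthogonal projection $\Pi$ of rank less than $d$, with $|\Pi w_1|\ge1/2$, is slow to order $l$. We claim that one set $\mathcal C=\mathcal C_{l_0}$ contains all admissible sequences.

Otherwise (D) yields a sequence of states with two slow projections. The first, $P$, has rank $d$, satisfies \eqref{S1} and \eqref{S2}, and has a quotient that is negligibly close to a rescaling of $N_0$. The second has smaller rank. Neither annihilates $w_1$, so by \eqref{minimal} both images contain the image of the splitting $\tilde P$ of the sequence. Hence $\tilde P$ has rank less than $d$.

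For $x\in\ker P$ we have $\nabla_x\tilde P=0$, and $B_x$ commutes with $\tilde P$ by Theorem~\ref{thm:splitting}(3). So $\Lie_x\tilde P=0$. By Lemmas~\ref{lem:quotient}(3) and~\ref{lem:GH}, $\tilde P$ descends to the quotient, transfers to $N_0$, and lifts to a slow projection onto a proper nonzero subbundle of the image of $P_0$. This contradicts \eqref{minimal}.

\emph{Step 2: the step size.}
The splitting of a sequence in $\mathcal C$ has rank at least $d$ by the definition of $\mathcal C$, and at most $d$ by the choice of $d$. For each state in $\mathcal C$ choose a projection $P$ of rank $d$, with $|Pw_1|\ge1/2$, that is slow to the highest possible order $l\le\lambda^{-1/4}$, and make it moderate as in Section~\ref{sec:notation}. Along every sequence in $\mathcal C$ this is the splitting. By (U), the errors in Proposition~\ref{prop:structure}, for $\psi=h_t$ and products of at most three factors, have a negligible bound $\eta$ that is uniform on $\mathcal C$. We choose a negligible $\Delta$ with $\eta=O(\Delta^i)$ for all $i$.

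\emph{Step 3: moves.}
Consider a state in $\mathcal C$ at $(t,p)$ with $t>\Delta$. For $t'\in[t-\Delta,t]$ and $\operatorname{dist}(p,p')\le\Delta^{1/2}$, its \emph{neighbour} at $(t',p')$ is a test of largest value among those in the image of $P$, taken in moving coordinates. Suppose that all neighbours belong to $\mathcal C$. We then make one of two moves.
\begin{enumerate}
\item[(a)] If $|\nu(p)|>\Delta$, we keep $t$ and move $p$ by $\Delta^2$ along the vertical geodesic in the direction of $\nu$. This multiplies distances in the quotient by $r(p')\le1-\Delta^3/2$.
\item[(b)] If $|\nu(p)|\le\Delta$, we pass to the time $t-\Delta$ and to the base point given by Proposition~\ref{prop:step}. This changes the quotient by $O(\Delta^{1+\gamma_*})$.
\end{enumerate}
At a fixed time, the projections chosen at two neighbours differ by $O(\Delta^9)$ in $C^1$, by Lemma~\ref{lem:stable} with $\delta=\Delta^{10}$. So the change of projection adds an error $O(\Delta^8)$ to either move. By (U), all these bounds are uniform.

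\emph{Step 4: conclusion.}
We start from the witness of $P_0$ and move repeatedly. Let $\mu$ be the product of the factors from (a). We stop when $t\le\Delta$, or $\mu<1-\eps$, or some neighbour does not belong to $\mathcal C$. There are at most $\Delta^{-3}$ moves (a) and at most $\eps^{-m}\Delta^{-1}$ moves (b). So the accumulated error is negligible, and the sequence of last states is admissible. Its quotient $N$ satisfies
\[
\Phi(N)\ge\mu^{-2}(1-2\eps^\alpha)-\eps^2 .
\]
By Lemma~\ref{lem:compare} we have $\Phi(N)\le1+\eps^{2-o(1)}$, which excludes $\mu<1-\eps$. By Lemmas~\ref{lem:compare} and~\ref{lem:stable}, every sequence of neighbours consists of states and is admissible, so it lies in $\mathcal C$ by Step~1. Therefore we stopped because $t\le\Delta$. By Lemma~\ref{lem:stable}(1) there is then a witness at time zero. This contradicts $\Phi_\rho(g_0)\le1/2$. \qed

\section{Metric and geodesic completeness}\label{sec:complete}
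In this section we deduce Theorem~\ref{thm:main}. We take $j\ge m+2$ as in Theorem~\ref{thm:curvature} and put $k_0=j+m$. We use Hamilton's interpolation inequalities \cite[Section~12]{Ha}: for a tensor $T$ on a closed manifold and $0<i<l$,
\begin{equation}\label{hamilton}
\|\nabla^iT\|_2\le C\|T\|_2^{1-i/l}\|\nabla^lT\|_2^{i/l},\qquad
\|\nabla^iT\|_{2l/i}\le C\|T\|_\infty^{1-i/l}\|\nabla^lT\|_2^{i/l},
\end{equation}
with constants independent of the metric. In particular $G$ controls $\|\nabla^ih\|_2$ for all $i\le k$.

\begin{lem}\label{lem:inj}
In the situation of Theorem~\ref{thm:curvature}, let $\rho$ be sufficiently small and let $g_0$ have injectivity radius at least $\rho$. Then all $g_t$ have injectivity radius at least $\rho/2$.
\end{lem}
\begin{proof}
The sectional curvatures are at most $\rho^{-2}$. While the injectivity radius is less than $\rho$, Klingenberg's lemma shows that it is half the length $\ell$ of a shortest geodesic loop, and that such a loop $c$ is a closed geodesic. These loops have no conjugate points, so $\ell$ is locally Lipschitz in $t$. Almost everywhere $\dot\ell=\int\langle df(c'),dh(c')\rangle$ in the arc length parametrization. The function $h\circ c$ has period $\ell$, and its $j$-th derivative is bounded by one. Hence $|dh(c')|\le\ell^{j-1}$, and $\ell$ decreases in total by at most $(2\rho)^j\rho^{-m}\le\rho$.
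\end{proof}

\begin{prop}\label{prop:balls}
Let $k\ge k_0$, and fix a smooth metric $\bar g$ on $M$. On every metric ball of $\Imm^k(M,\RR^n)$ we have $C^{-1}\bar g\le g\le C\bar g$ and $\|h\|_{H^k(\bar g)}\le C\|h\|_G$.
\end{prop}
\begin{proof}
The metric $G$ is smooth and strong on $\Imm^k(M,\RR^n)$ by the multiplication properties of Sobolev spaces. By density it suffices to consider smooth paths of smooth immersions, of length at most $\ell$, that start at a fixed smooth immersion.

Reparametrize such a path so that $|\nabla^ih_t|\le1$ for $i\le j$, on an interval of length $\tau\le1+\int\|h_t\|_{C^j(g_t)}dt$. Put $\rho=\min(\rho_1,\tau^{-1/m})$, where $\rho_1$ is small in terms of $g_0$. Theorem~\ref{thm:curvature} and Lemma~\ref{lem:inj} show that normal coordinates of $g_t$ are uniformly bi-Lipschitz on balls of radius $\rho/4$. The scalar Sobolev inequalities on these balls and Kato's inequality give, for every $h$,
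\begin{equation}\label{sobolev}
\|h\|_{C^j(g_t)}\le C\rho^{-m/2}\|h\|_G .
\end{equation}
Hence $\tau\le1+C\ell\max(\rho_1^{-m/2},\tau^{1/2})$. So $\tau$ is bounded in terms of $\ell$ and $g_0$, and \eqref{sobolev} holds with a uniform constant. Since $|\partial_tg|\le2|dh|$, the first claim follows.

The tensor $\bar\nabla^kh$ is a sum of contractions of $\nabla^ih$, $1\le i\le k$, with products of derivatives $\bar\nabla^{l}df$ of total order $k-i$, and the coefficients are bounded. Put $b=(i-1)/(k-1)$. By \eqref{hamilton} for $T=dh$ and by \eqref{sobolev}, we have $\|\nabla^ih\|_{2/b}\le C\|h\|_G$. By the Gagliardo--Nirenberg inequalities for $\bar g$, the product has $L^{2/(1-b)}$-norm at most $C(1+\|f\|_{H^k(\bar g)})$. Therefore
\[
\|h\|_{H^k(\bar g)}\le C\big(1+\|f\|_{H^k(\bar g)}\big)\|h\|_G .
\]
For $h=\partial_tf$, Gronwall's lemma bounds $\|f\|_{H^k(\bar g)}$, and the second claim follows.
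\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the criterion of \cite[Theorem~2.1]{BMW} for a smooth strong metric $G$ on an open subset of a Hilbert space. If on every metric ball $G$ dominates the Hilbert norm, and the closure of the ball lies in the open subset, then $G$ is metrically and geodesically complete. If moreover the energy is weakly sequentially lower semicontinuous on $H^1$-paths with fixed endpoints, then minimizing geodesics exist in each component.

Proposition~\ref{prop:balls} gives the first two hypotheses. For the third, consider a sequence of paths $f$ of bounded energy that converges weakly in $H^1([0,1],H^k)$. It stays in a metric ball and converges strongly in $C([0,1],H^{k-1})$. The fields $\nabla^i\partial_tf$, $i\le k$, are bounded in $L^2([0,1]\times M)$. They converge as distributions, because they are linear in $\partial_tf$ with strongly convergent coefficients, once the terms that contain $\bar\nabla^kf$ are integrated by parts. So they converge weakly in $L^2$. As the metrics $g$ converge uniformly, the energy is lower semicontinuous. This proves (1), (3), and (2) for $l=k$.

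The exponential map is now smooth, globally defined and equivariant under reparametrizations. By Bruveris' extension \cite{Br17} of the regularity argument of Ebin and Marsden \cite{EM}, a smooth equivariant map between open subsets of $H^k$-spaces restricts to a smooth map of the $H^l$-spaces for all integers $l\ge k$ and for $l=\infty$. This proves (2).
\end{proof}

\begin{rem}[Open cases]
The proof of Theorem~\ref{thm:curvature} is by contradiction and gives no explicit value of $k_0$. It does not decide whether Theorem~\ref{thm:main} holds for every $k>m/2+1$. The flatness of the ambient space is used in \eqref{gauge}, in Lemma~\ref{lem:inj}, and whenever the components of $h$ are treated as functions. We make no claim about curved ambient spaces.
\end{rem}

\appendix
\section{The linearized structure equations}\label{app}
In this appendix we complete the proof of Proposition~\ref{prop:step}, whose notation we keep. Constants $C$ in exponents of $\Delta$ and in orders of derivatives are independent of $s$.

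\begin{lem}\label{lem:linear}
There is a section $V$ of $W$ along $\mathcal F$, of size and Lipschitz constant $O(\Delta^{9/10})$, such that the following holds up to $O(\Delta^{1+\gamma_*})$.
\begin{enumerate}
\item The function $\langle V,c'\rangle$ is constant along horizontal lifts $c$ in $\mathcal F$ of unit speed geodesics of $N$.
\item Along a curve $b\colon[0,1]\to\mathcal F$ with velocity $Z(\alpha)$, $|\alpha|\le1$, the increment of $d\pi(V)$ is $\int d\pi(\zeta\dot b)$.
\end{enumerate}
\end{lem}

\subsection{Calculus along $\mathcal F$}
By the statement on products in Proposition~\ref{prop:structure}, orthogonal endomorphisms among the $J_y$ are multiples of anticommuting complex structures. If there are two of them, $J_1$ and $J_2$, then all $J_y$ and $(D_xJ)_y$ lie in the span of $J_1$, $J_2$ and $J_3=J_1J_2$. Indeed, a component orthogonal to these would anticommute with all three. At each point we may thus write
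\[
Z(X,X')=\sum_{a\le3}\omega_a(X,X')Z_a,\qquad\omega_a=\langle J_a\cdot,\cdot\rangle,
\]
with orthogonal vectors $Z_a$ of lengths $z_1\ge z_2\ge z_3\ge0$. Then $J_{Z_a}=z_a^2J_a$. By \eqref{S2} the $z_a$ are constant along $W$, and hence along the image of $Z$.

Fix constants $0<\gamma_1<\dots<\gamma_5<1$, with $\gamma_5$ and all ratios $\gamma_i/\gamma_{i+1}$ sufficiently small in terms of $m$. Choose $s$ so large that $\theta<\gamma_1$, and put $\gamma_*=\gamma_1$. For some $i\le4$ no $z_a$ lies in $(\Delta^{\gamma_{i+1}},\Delta^{\gamma_i})$. We treat the $Z_a$ below this interval as errors and set them equal to zero. If none remains, then $V=0$ proves the lemma. If one remains, we put $\fz=\RR J_1$. Otherwise we put $\fz=\operatorname{span}(J_1,J_2,J_3)$. The indices $a,b,c$ range over this basis of $\fz$.

Call a field \emph{tame} if it and the finitely many derivatives used below are $O(\Delta^{-C\gamma_i})$. The distribution spanned by $W$ and the remaining $Z_a$ is tame near $\mathcal F$. By \eqref{bracket} it is involutive up to $O(\Delta^{\gamma_{i+1}/2})$ along its integral curves from $\mathcal F$. Exponentiating a tame frame, we obtain through each point of $\mathcal F$ a \emph{leaf} of radius $\Delta^{C\gamma_i}$, which is tangent to the distribution up to $O(\Delta^{\gamma_{i+1}/3})$. On it $|\nu|=O(\Delta)$.

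The fields $\beta$, $\zeta$ and $\nabla'P'-\nabla P$ are only controlled in $C^1$, so we differentiate them weakly. We divide them by $\Delta^{1-\theta}$. For a generalized section on a leaf we write $T\approx0$ if it is a sum of derivatives, of order at most $C$, of fields of size $O(\Delta^{\gamma_{i+1}/C})$. This relation survives differentiation along the leaf and multiplication by tame fields. For fields of tame size it is equivalent, by mollification, to a bound of the same form for the averages at a scale $\Delta^{\gamma_{i+1}/C}$. So pointwise linear algebra may be applied to it. For fields with tame Lipschitz constant it implies such a bound pointwise. It suffices to find $V$, a tame linear function of $\zeta\circ Z$, with
\begin{equation}\label{goal}
\langle D_XV,X\rangle\approx0,\qquad\Lie_{Z_a}V\approx\zeta Z_a .
\end{equation}
Indeed, we can then mollify, integrate along arcs of length $\Delta^{C\gamma_i}$, and sum. In the original normalization the error is $O(\Delta^{1-\theta+\gamma_{i+1}/C})=O(\Delta^{1+\gamma_*})$.

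\subsection{The equations}
Let $I=1-\beta/2+\zeta-\zeta^T+\dots$ be the bundle isometry from $g$ to $g'$ that maps $W$ to $W'$ and $U$ to $U'$. To first order $I^{-1}\nabla'I=\nabla+\chi$, where for arbitrary vectors $e,e',e''$
\[
\langle\chi_ee',e''\rangle=\tfrac12(\nabla_{e'}\beta)(e,e'')-\tfrac12(\nabla_{e''}\beta)(e,e')+\langle\nabla_e(\zeta-\zeta^T)e',e''\rangle .
\]
Write $J+\dot J$ and $\nu+\dot\nu$ for the pullbacks of $J'$ and $\nu'$ by $I$. We insert \eqref{beta} and compare \eqref{S1} for the two metrics. On a leaf $\nu$, $\varphi$ and $d\varphi(X)$ drop out, and we obtain
\begin{align}
(\Lie_x\zeta)y&\approx\tfrac12\grad\beta(x,y)+J_y\zeta x+J_x\zeta y,\label{E1}\\
(D_X\zeta)y&\approx\big(\tfrac12J_{\beta y}-\dot J_y\big)X-\big(\langle\dot\nu,y\rangle+d\varphi(y)\big)X .\label{E2}
\end{align}
Here $\grad\beta(x,y)\in W$ is dual to $X\mapsto(D_X\beta)(x,y)$. Put $(e\wedge e')X=\langle e,X\rangle e'-\langle e',X\rangle e$ and $Y_a=\zeta Z_a$. The diagonal blocks of $\chi_X$ are
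\[
\chi_X^W=\sum_aY_a\wedge J_aX,\qquad\chi^U_Xy=Z(X,\zeta y)-\zeta^TJ_yX .
\]
Comparing the equations $D_XJ=0$ for the two metrics gives
\begin{equation}\label{E3}
(D_X\dot J)_y\approx(D_{\zeta^TX}J)_y-[\chi^W_X,J_y]+J_{\chi^U_Xy}.
\end{equation}

Derivatives of $Y_b$, and of $C_b$ below, mean derivatives of the tensors $\alpha\mapsto\zeta Z(\alpha)$ and so on, evaluated at $\alpha=J_b$. For $y=Z_b$ the last term of \eqref{E2} drops out, by $J'_{\nu'}=0$ and $d\varphi\circ Z\approx0$. Hence
\begin{equation}\label{hk}
D_XY_b\approx C_bX,\qquad C_b=\tfrac12J_{\beta Z_b}-\dot J_{Z_b}\in\so(W).
\end{equation}
Put $E_{ab}=\Lie_{Z_b}Y_a$. The right side of \eqref{E1} is symmetric, and $\Lie_{Z_b}$ commutes with $D_X$ by \eqref{bracket}. Therefore
\begin{equation}\label{cocycle}
E_{ab}-E_{ba}\approx\zeta[Z_b,Z_a],\qquad\langle D_XE_{ab},X\rangle\approx0 .
\end{equation}

We compute $D_XC_b$ in two ways. By \eqref{killing}, $(D_{\zeta^TX}J)_{Z_b}\approx-(D_{Z_b}J)_{\zeta^TX}$. This lies in $\fz$; if $\dim\fz=1$ we use here that \eqref{killing} gives $D_{Z_1}J_1\approx0$. Thus \eqref{E1} and \eqref{E3} yield
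\begin{equation}\label{first}
D_XC_b\approx\sum_a\langle E_{ab}+F_{ab},X\rangle J_a-z_b^2\sum_a\big(J_bY_a\wedge J_aX+Y_a\wedge J_bJ_aX\big).
\end{equation}
The vector $F_{ab}$ is linear in the $Y_c$, with coefficients $O(z_1^2)$. If $\dim\fz=1$, then $F_{11}=-2z_1^2J_1Y_1$.

On the other hand, the Ricci identity, \eqref{bracket} and \eqref{cocycle} give
\begin{equation}\label{ricci}
(D_XC_b)X'-(D_{X'}C_b)X\approx R^N(X,X')Y_b+2\sum_a\omega_a(X,X')E_{ab}.
\end{equation}
Since $C_b$ is skew, we can solve this by cyclic permutation, as for Killing fields:
\begin{equation}\label{second}
D_XC_b\approx R^N(X,Y_b)+\sum_a\big(J_aX\wedge E_{ab}-\langle E_{ab},X\rangle J_a\big).
\end{equation}
Subtracting \eqref{first} from \eqref{second} we find, modulo $\fz$,
\begin{equation}\label{star}
R^N(X,Y_b)+\sum_aJ_aX\wedge E_{ab}+z_b^2\sum_a\big(J_bY_a\wedge J_aX+Y_a\wedge J_bJ_aX\big)\approx0 .
\end{equation}
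The bundle $\fz$ is preserved by $D_X$ and by $\Lie_{Z_a}$, so $R^N(X,X')$ normalizes it. We also recall that $\Phi(N)\ge1/2$ by Lemma~\ref{lem:compare}, and we write $d=\dim N$.

\subsection{The complex case}
Let $\dim\fz=1$, and drop the indices.

Suppose that $d\ge4$. Modulo $\mathfrak u(W)$ we have $R^N\approx0$ and $Y\wedge X\equiv-JY\wedge JX$. So \eqref{star} says that $JX\wedge(E-2z^2JY)$ commutes with $J$ for all $X$. This forces $E\approx2z^2JY$. The field $V=-JY/(2z^2)$ satisfies $\Lie_ZV\approx Y$ and $V\approx-E/(4z^4)$. By \eqref{cocycle} this proves \eqref{goal}.

Suppose that $d=2$, and write $C=cJ$ and $K_N$ for the Gauss curvature. Equations \eqref{first} and \eqref{second} say that the horizontal gradient of $c$ is both $E-2z^2JY$ and $K_NJY-2E$. Thus
\[
3E\approx(K_N+2z^2)JY,\qquad3\grad c\approx(K_N-4z^2)JY .
\]
We insert the first relation into $\langle D_XE,X\rangle\approx0$. The trace-free part and the trace give
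\[
dK_N\otimes Y\approx0,\qquad(K_N+2z^2)c\approx0 .
\]
For the second kind of functional, $\Phi(N)\ge1/2$ implies $|dK_N|\ge\eps^{O(1)}$ on some ball of radius $\eps^{O(1)}$. For the first kind, $|K_N|\ge A/4\gg z^2$ on such a ball. In both cases $Y\approx0$ and $c\approx0$ over this ball. Along horizontal curves $(Y,c)$ solves a linear system with $|K_N|+z^2\le\eps^{-2}$, so Gronwall's lemma over lengths $O(\eps)$ gives $Y\approx0$ on $\mathcal F$. We take $V=0$.

\subsection{The quaternionic case}
Let $\dim\fz=3$, so that $z_2\ge\Delta^{\gamma_i}$. We put $J_0=\operatorname{Id}$, and sum over the repeated index $c$. We claim that
\begin{equation}\label{qk}
R^N(X,X')\approx R_0(X,X')-\kappa\Big(\sum_{l=0}^3J_lX\wedge J_lX'+2\sum_a\omega_a(X,X')J_a\Big),
\end{equation}
where $R_0$ is a Ricci-flat curvature tensor with values in $\mathfrak{sp}(W)$. For $d\ge8$ this is Alekseevskii's decomposition of the curvature tensors with values in $\mathfrak{sp}(W)\oplus\fz$; see \cite{Al} and \cite[Chapter~14]{Be}.

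For $d=4$ we have $\fz=\Lambda^+$, and we use \eqref{bracket}. It shows that $Z([R^N(\alpha'),\alpha])\approx0$ if $\alpha\in\Lambda^+$ and either $\alpha'\in\Lambda^-$ or $\alpha'=\alpha$. The kernel of $Z$ on $\Lambda^+$ has dimension at most one. So the trace-free Ricci tensor vanishes and $R^N$ is scalar on $\Lambda^+$, which is \eqref{qk}.

In both cases $\kappa$ is constant by Schur's lemma. Moreover \eqref{bracket} gives $[Z_a,Z_b]\approx-2\kappa\,\epsilon_{abc}Z_c$, and in particular $\kappa\lesssim1$. Equation \eqref{star} now reads, modulo $\fz$,
\begin{equation}\label{star2}
R_0(X,Y_b)+(z_b^2-\kappa)\sum_{l=0}^3J_lX\wedge J_lY_b+\sum_aJ_aX\wedge(E_{ab}-z_b^2S_{ab})\approx0,
\end{equation}
where $S_{ab}=J_aY_b+J_bY_a+\epsilon_{abc}Y_c$.

Suppose that $d=4$. The $\Lambda^-$-part of the two sums in \eqref{star2} has the form $(X\wedge e)^-$ for a vector $e$. The Ricci contraction gives $e\approx0$. So $R_0(\cdot,Y_b)\approx0$, which for an anti-self-dual Weyl tensor implies $|R_0|\,|Y_b|\approx0$. Since $\Phi(N)\ge1/2$, we have $|R_0|\ge\eps^{O(1)}$ on a ball of radius $\eps^{O(1)}$. Over this ball $Y_b\approx0$ and $C_b\approx0$.

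As a three-tensor, the difference of the $E$-terms in \eqref{second} and \eqref{first} is $3(\operatorname{Alt}-\operatorname{Id})\sum_aE_{ab}\otimes\omega_a$. This determines the $E_{ab}$, because no nonzero element of $W\otimes\Lambda^+$ is alternating. Hence $D_XC_b$ is a linear function of the $Y_c$ with coefficients $O(\eps^{-2})$. Gronwall's lemma gives $Y_b\approx0$ on $\mathcal F$, and we take $V=0$.

Suppose finally that $d\ge8$. By \eqref{star2}, the last sum in it lies in $\mathfrak{sp}(W)\oplus\fz$. As a two-form it vanishes on $(\mathbb HX)^\perp$, so it lies in $\mathfrak{sp}(W)$. It maps $X$ into $\mathbb HX$, and hence it preserves $\mathbb HX$. Evaluating it on $J_aX$ shows that $E_{ab}-z_b^2S_{ab}\in\mathbb HX$ for every $X$. Therefore
\[
E_{ab}\approx z_b^2S_{ab},\qquad(z_b^2-\kappa)Y_b\approx0,\qquad(z_b^2-\kappa)E_{ab}\approx0 .
\]
The second relation is the Ricci contraction of \eqref{star2}. The third follows from the second by \eqref{hk} and \eqref{ricci}, because $Z^TZ-\kappa$ is parallel along $W$.

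If $|\kappa|\le z_2^2/2$, these relations give $Y_1\approx Y_2\approx0$ and $0\approx E_{21}\approx-z_1^2Y_3$. We then take $V=0$.

Otherwise $1/\kappa$ is tame. Put $\Theta_{ab}=E_{ab}-\kappa S_{ab}$. The three relations give $z_b^2\Theta_{ab}\approx0$ and $\Theta_{bb}\approx0$, and \eqref{cocycle} gives $\Theta_{ab}\approx\Theta_{ba}$. For $a\ne b$ one of $z_a,z_b$ is at least $z_2$. Hence $E_{ab}\approx\kappa S_{ab}$ for all $a,b$. We define
\[
V=-\frac1{4\kappa}\sum_bJ_bY_b\approx-\frac1{8\kappa^2}\sum_bE_{bb}.
\]
Then $\langle D_XV,X\rangle\approx0$ by \eqref{cocycle}, and the quaternion relations give
\[
\Lie_{Z_a}V\approx-\frac14\sum_bJ_b\big(J_aY_b+J_bY_a-\epsilon_{abc}Y_c\big)=Y_a .
\]
This is \eqref{goal}, and the proof of Lemma~\ref{lem:linear} is complete. \qed

\end{document}
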